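\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Poly}{\mathcal{P}}
\newcommand{\Std}{\mathcal{S}}
\newcommand{\Exp}{\mathcal{B}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Radon measures and $C^{k,\alpha}$ submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75; Secondary 26B35, 58C25}
\keywords{Radon measure, higher-order rectifiability, identification problem, Glaeser refinement, Lusin approximation}

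\begin{abstract}
We solve the identification problem for higher-order rectifiability. For all $m<n$, $k\geq 1$ and $0\leq\alpha\leq 1$, we give a pointwise test that separates an arbitrary Radon measure on $\RR^n$ into a part carried by $m$-dimensional $C^{k,\alpha}$ submanifolds and a part singular to them. Earlier characterizations assume density bounds and are phrased in terms of approximate Taylor expansions. We show by an Ahlfors regular example that such expansions do not suffice in general. Our test starts with the polynomials that vanish at a point and repeatedly discards those that are incompatible with most nearby points, where ``most'' is measured on shifted dyadic cubes. This version of the Glaeser refinement stabilizes almost everywhere after $\binom{n+k}{k}-1$ rounds. The same method characterizes Lusin approximation by $C^{k,\alpha}$ functions with respect to any Radon measure, and shows that a measure which is $C^k$ rectifiable for every $k$ is $C^\infty$ rectifiable.
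\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

One way to describe a measure is through the dimension and smoothness of the sets that hold its mass. Given a family of Borel sets, any Radon measure splits into a part that lives on countably many members of the family and a part that vanishes on all of them. The splitting comes from an exhaustion argument, which does not say which points belong to which part. The \emph{identification problem} \cite{Badger} asks for a pointwise test that does. For arbitrary Radon measures on $\RR^n$, such tests were found by Badger and Schul for rectifiable curves \cite{BS} and by Badger and Naples for Lipschitz graphs \cite{BN}. The study of submanifolds of class $C^{k,\alpha}$ from this point of view began with Anzellotti and Serapioni \cite{AS}. Santilli \cite{Santilli} characterized the higher-order rectifiable sets of finite Hausdorff measure. Further criteria are due to Kolasi\'nski \cite{Kol}, Ghinassi \cite{Ghinassi}, Del Nin and Idu \cite{DI}, and, in Carnot groups, Idu and Maiale \cite{IM}. These results concern Hausdorff measures or measures with bounds on their densities. The identification problem for $C^{k,\alpha}$ submanifolds is recorded as open in \cite[Problem 4.11]{Badger}. Even the $C^1$ case does not reduce to Lipschitz graphs, because Lipschitz functions need not have $C^1$ Lusin approximations with respect to a singular measure \cite{MM}.

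Here we solve this problem for every Radon measure, in every dimension and codimension, and for every class $C^{k,\alpha}$ with $k\geq1$, as well as for $C^\infty$. We attach to each point $x$ a linear subspace $T^{k,\alpha}(\mu,x)$, computed from the behavior of $\mu$ near $x$ by a bounded number of approximate limits. The part of $\mu$ carried by $m$-dimensional submanifolds is the part where this subspace has dimension at most $m$; see Theorem \ref{t:main}. The construction is a measure-theoretic counterpart of the refinement procedure developed for Whitney's extension problem by Glaeser \cite{Glaeser}, Bierstone, Milman and Paw{\l}ucki \cite{BMP}, and Fefferman \cite{Fefferman}, and applied to manifolds by O'Neill \cite{ONeill}. Those works decide whether a given compact set admits a smooth interpolant. In our problem the set is not given and has to be found inside the support of the measure. From extension theory we use only Whitney's classical theorem.

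\subsection*{Submanifolds and Higher-Order Rectifiability}
Fix integers $n\geq1$ and $k\geq 1$ and a number $\alpha\in[0,1]$. A function is of class $C^{k,\alpha}$ if it is of class $C^k$ and its derivatives of order $k$ are locally $\alpha$-H\"older; we set $C^{k,0}=C^k$. A set $\Gamma\subseteq\RR^n$ is an \emph{$m$-dimensional $C^{k,\alpha}$ submanifold} if each of its points has an open neighborhood $U$ such that $\Gamma\cap U=\{F=0\}$ for some $F\in C^{k,\alpha}(U,\RR^{n-m})$ whose derivative has rank $n-m$ everywhere. Equivalently, $\Gamma$ is locally a $C^{k,\alpha}$ graph over an $m$-plane.

Throughout, $\mu$ is a Radon measure on $\RR^n$, viewed as a Borel regular outer measure, and ``a.e.''\ refers to $\mu$. Following \cite{Badger}, $\mu$ is \emph{carried by} a family of sets if countably many of them cover all but a null set, and is \emph{singular to} the family if each of them is null. We write $\mu\res E$ for the restriction of $\mu$ to $E$, $B(x,r)$ for the closed ball, and $G(n,m)$ for the set of $m$-dimensional subspaces of $\RR^n$.

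For a set of finite $\Haus^m$ measure, rectifiability of class $C^{k,\alpha}$ is equivalent to the existence almost everywhere of an approximate Taylor expansion of that order \cite[Theorem 1.2]{Santilli}. The case $k=1$ reads as follows; see also \cite{DI}.

\begin{theorem}[Santilli; Del Nin and Idu]\label{t:known}
Let $1\leq m\leq n-1$ and $0<\alpha\leq1$, and let $E\subseteq\RR^n$ be a Borel set with $\Haus^m(E)<\infty$. Then $\Haus^m\res E$ is carried by $m$-dimensional $C^{1,\alpha}$ submanifolds if and only if for $\Haus^m$-a.e.\ $x\in E$ there are $V\in G(n,m)$ and $M>0$ such that
\[
\lim_{r\downarrow0}r^{-m}\Haus^m\big(\{y\in E\cap B(x,r):\dist(y-x,V)>M|y-x|^{1+\alpha}\}\big)=0.
\]
\end{theorem}

Two obstacles stand in the way of an extension to all measures. The first is that densities computed on centered balls are too weak when the measure is not doubling. This is shown by \cite[Example 5.5]{CKRS}.

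\begin{theorem}[Cs\"ornyei, K\"aenm\"aki, Rajala and Suomala]\label{t:ckrs}
There are a nonzero Radon measure $\mu$ on $\RR^2$, singular to Lipschitz graphs, and a line $V\in G(2,1)$ such that for every $M>0$ and a.e.\ $x$,
\[
\lim_{r\downarrow0}\frac{\mu(\{y\in B(x,r):\dist(y-x,V)>M|y-x|\})}{\mu(B(x,r))}=0.
\]
\end{theorem}

The second obstacle is present even for doubling measures. A thin set need not determine its Taylor polynomials, and pointwise expansions at different points need not fit together; see Theorem \ref{t:example}. We overcome the first obstacle by changing the notion of density and the second by iterating the test.

\subsection*{Thick Sets}
Let $\Delta$ be the countable family of all cubes
\[
v+2^{-j}\big(p+[0,1)^n\big),\qquad v\in\{0,\tfrac13\}^n,\quad p\in\ZZ^n,\quad j=0,1,2,\dots.
\]
Thus $\Delta$ consists of $2^n$ translated copies of the dyadic grid. We say that $S\subseteq\RR^n$ is \emph{thick at $x$} if for every $\varepsilon>0$,
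\[
\mu(Q\setminus S)\leq\varepsilon\,\mu(Q)\quad\text{for all sufficiently small $Q\in\Delta$ containing $x$.}
\]
Neighborhoods of $x$ and sets of full measure are thick at $x$, and so is the intersection of two sets that are thick at $x$.

Let $g:\RR^n\to[0,\infty]$ and $h:\RR^n\to[0,\infty)$. We write $g(y)=O_\mu(h(y))$ at $x$ if the set $\{y:g(y)\leq Mh(y)\}$ is thick at $x$ for some $M>0$. We write $g(y)=o_\mu(h(y))$ at $x$ if this set is thick at $x$ for every $M>0$. Finally, $g$ is \emph{negligible at $x$} if
\[
g(y)=O_\mu(|x-y|^{k+\alpha})\ \text{ when }\alpha>0,\qquad g(y)=o_\mu(|x-y|^{k})\ \text{ when }\alpha=0.
\]
Sums and positive multiples of negligible functions are negligible, as is any function bounded by a negligible function on a set that is thick at $x$. The function $|x-y|^{k+1}$ is negligible at $x$.

\subsection*{Bundles and Refinements}
Let $\Poly=\Poly_k$ be the space of real polynomials of degree at most $k$ in the variable $t\in\RR^n$, and put
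\[
d=\dim\Poly=\binom{n+k}{k}.
\]
Let $J_xF=J^k_xF\in\Poly$ be the Taylor polynomial of $F$ at $x$. We measure the size of a polynomial $P$ at location $x$ and scale $r\geq0$ by
\[
|P|_{x,r}=\sum_\beta\frac{|\partial^\beta P(x)|}{\beta!}\,r^{|\beta|}\qquad(0^0=1).
\]
An \emph{ideal at $x$} is a linear subspace $I\subseteq\Poly$ such that $J_x(\varphi P)\in I$ for every $P\in I$ and every polynomial $\varphi$. A \emph{bundle} (of order $k$) is a family $H=(H_x)_{x\in\RR^n}$ in which each $H_x\subseteq\Poly$ is either empty or a translate of an ideal at $x$. It is \emph{Borel} if its graph $\{(x,P):P\in H_x\}$ is a Borel set. The extent to which a polynomial $P$ at $x$ fails to match the bundle at $y$ is
\[
\delta_H(x,P,y)=\inf\{|P-P'|_{x,|x-y|}:P'\in H_y\},\qquad\inf\emptyset=\infty.
\]
We define the \emph{$\mu$-refinement} $H'$ of $H$ by
\begin{equation}\label{e:refine}
H'_x=\{P\in H_x:\ y\mapsto\delta_H(x,P,y)\text{ is negligible at }x\},
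\end{equation}
and we set $H^{(0)}=H$ and $H^{(l+1)}=(H^{(l)})'$. By Lemma \ref{l:bundle}, the refinement of a Borel bundle is a Borel bundle.

Starting from the bundle $I_x=\{P\in\Poly:P(x)=0\}$, which carries no information about $\mu$, we define
\[
T^{k,\alpha}(\mu,x)=\{v\in\RR^n:\nabla P(x)\cdot v=0\text{ for all }P\in I^{(d-1)}_x\}.
\]
This subspace depends only on the restriction of $\mu$ to an arbitrarily small neighborhood of $x$.

\begin{theorem}[Main Theorem]\label{t:main}
Let $0\leq m\leq n-1$, $k\geq1$ and $0\leq\alpha\leq1$. For every Radon measure $\mu$ on $\RR^n$, the measures
\begin{align*}
\mu_{\mathrm{rect}}&=\mu\res\{x\in\RR^n:\dim T^{k,\alpha}(\mu,x)\leq m\},\\
\mu_{\mathrm{sing}}&=\mu\res\{x\in\RR^n:\dim T^{k,\alpha}(\mu,x)>m\}
\end{align*}
give the unique decomposition of $\mu$ into a Radon measure carried by $m$-dimensional $C^{k,\alpha}$ submanifolds and a Radon measure singular to them. Moreover, if $\Gamma$ is any such submanifold, then $T^{k,\alpha}(\mu,x)\subseteq T_x\Gamma$ at a.e.\ $x\in\Gamma$.
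\end{theorem}

In particular, $T^{k,\alpha}(\mu,x)$ is almost everywhere either $\RR^n$ or the tangent plane to a submanifold of least dimension carrying that part of $\mu$. Up to null sets, it therefore does not depend on the choice of grids.

\subsection*{Consequences}
When $k=1$, the test can be stated in terms of planes alone. For the class $C^1$ one round is enough, and the classical criterion by approximate tangent planes becomes valid for all measures. By Theorem \ref{t:ckrs}, the next statement is false if thickness is replaced by density on centered balls.

\begin{corollary}\label{c:C1}
The part of a Radon measure $\mu$ carried by $m$-dimensional $C^1$ submanifolds is the restriction of $\mu$ to the set of $x$ for which some $V\in G(n,m)$ satisfies $\dist(y-x,V)=o_\mu(|y-x|)$ at $x$.
\end{corollary}

\begin{corollary}\label{c:C1a}
Let $0<\alpha\leq1$. At each $x$ there is a smallest subspace $V=T_1(x)$ such that $\dist(y-x,V)=O_\mu(|y-x|^{1+\alpha})$ at $x$. For $l\geq1$ there is a smallest subspace $V=T_{l+1}(x)$ containing $T_l(x)$ such that
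\[
\sup\{\dist(v,V):v\in T_l(y),\ |v|\leq1\}=O_\mu(|y-x|^\alpha)\quad\text{at }x.
\]
The part of $\mu$ carried by $m$-dimensional $C^{1,\alpha}$ submanifolds is $\mu\res\{x:\dim T_n(x)\leq m\}$.
\end{corollary}

The criterion in Theorem \ref{t:known} corresponds to the first of these $n$ rounds. For general measures, $n-1$ rounds can be necessary.

\begin{theorem}\label{t:example}
Let $n\geq3$ and $0<\alpha\leq1$. There are an Ahlfors regular probability measure $\mu$ with compact support $E\subseteq\RR^n$ and a constant $C$ such that:
\begin{enumerate}
\item for every $x\in E$ there is $V_x\in G(n,2)$ with $\dist(y-x,V_x)\leq C|y-x|^{1+\alpha}$ for all $y\in E$;
\item $\dim T_l(x)=l+1$ for every $x\in E$ and $1\leq l\leq n-1$;
\item $\mu$ is singular to $C^{1,\alpha}$ submanifolds of every dimension $m\leq n-1$.
\end{enumerate}
\end{theorem}

For Lebesgue measure, the functions that agree with a smooth function off a small set were characterized through approximate Taylor polynomials by Whitney \cite{Whitney51}, Isakov \cite{Isakov}, and Liu and Tai \cite{LT}. We obtain a characterization for every Radon measure.

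\begin{theorem}\label{t:lusin}
Let $f:\RR^n\to\RR$ be Borel, let $H_x=\{P\in\Poly:P(x)=f(x)\}$, and let $Z$ be a Borel set with $\mu(Z)<\infty$. The following are equivalent.
\begin{enumerate}
\item For every $\varepsilon>0$ there is $F\in C^{k,\alpha}(\RR^n)$ with $\mu(Z\cap\{F\neq f\})<\varepsilon$.
\item $H^{(d)}_x\neq\emptyset$ at a.e.\ $x\in Z$.
\end{enumerate}
\end{theorem}

A function on a compact set may have a $C^k$ extension for every $k$ and yet no $C^\infty$ extension \cite{Pawlucki}. This phenomenon disappears when sets of small measure may be discarded, whatever the measure.

\begin{theorem}\label{t:smooth}
Let $\mu$ be a Radon measure on $\RR^n$.
\begin{enumerate}
\item The part of $\mu$ carried by $m$-dimensional $C^\infty$ submanifolds is
\[
\mu\res\{x:\dim T^{k,0}(\mu,x)\leq m\text{ for all }k\geq1\}.
\]
In particular, if $\mu$ is carried by $m$-dimensional $C^k$ submanifolds for every $k$, then it is carried by $m$-dimensional $C^\infty$ submanifolds.
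\item If condition \textup{(1)} of Theorem \ref{t:lusin} holds in the class $C^k$ for every $k$, then it holds in the class $C^\infty$.
\end{enumerate}
\end{theorem}

\subsection*{Organization}
In \S\ref{sec:sufficient} we construct smooth functions from bundles that refinement leaves unchanged. In \S\ref{sec:necessary} we show that refinement does not remove the jets of smooth functions, and deduce that it stabilizes. Theorems \ref{t:main} and \ref{t:lusin} and the two corollaries are proved in \S\ref{sec:main}, Theorem \ref{t:smooth} in \S\ref{sec:smooth}, and Theorem \ref{t:example} in \S\ref{sec:example}. Some remarks on the definitions are collected in \S\ref{sec:variations}.

\section{Sufficient Conditions}\label{sec:sufficient}

We begin with some elementary estimates. For all polynomials $P$ and $\varphi$,
\begin{equation}\label{e:alg}
|J_xP|_{x,r}\leq|P|_{x,r},\qquad|\varphi P|_{x,r}\leq|\varphi|_{x,r}|P|_{x,r},\qquad|P|_{y,r}\leq|P|_{x,r+|x-y|}.
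\end{equation}
The last inequality follows by expanding $(t-x)^\beta=((t-y)+(y-x))^\beta$. If $P\in\Poly$, then
\begin{align}
|P|_{x,s}\leq|P|_{x,r}&\leq(r/s)^k|P|_{x,s}&&\text{when }0<s\leq r,\label{e:scale}\\
|P|_{y,r}&\leq2^k|P|_{x,r}&&\text{when }|x-y|\leq r.\label{e:move}
\end{align}
If $F$ is of class $C^{k,\alpha}$ near $x$, Taylor's theorem applied to the derivatives of $F$ gives, as $y\to x$,
\begin{equation}\label{e:taylor}
|J_xF-J_yF|_{x,|x-y|}=\begin{cases}O(|x-y|^{k+\alpha})&\text{if }\alpha>0,\\ o(|x-y|^k)&\text{if }\alpha=0.\end{cases}
\end{equation}

Let $K\subseteq\RR^n$ be compact. A family $(P_x)_{x\in K}$ in $\Poly$ is a \emph{Whitney field} of class $C^{k,\alpha}$ if for some $M>0$ (when $\alpha>0$), or for every $M>0$ (when $\alpha=0$), there is $\rho>0$ such that
\[
|P_x-P_y|_{x,|x-y|}\leq M|x-y|^{k+\alpha}\quad\text{for all }x,y\in K\text{ with }|x-y|\leq\rho.
\]
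Whitney fields on $K$ form a vector space. They are continuous and hence bounded, so the restriction to nearby pairs of points is harmless. We use two classical theorems. For the first see \cite{Whitney34}, \cite[Chapter I]{Malgrange} and \cite[Chapter VI, Theorem 4]{Stein}; for the second see \cite[Theorem 18.18]{Kechris}.

\begin{theorem}[Whitney]\label{t:whitney}
If $(P_x)_{x\in K}$ is a Whitney field of class $C^{k,\alpha}$, then there is $F\in C^{k,\alpha}(\RR^n)$ with $J_xF=P_x$ for all $x\in K$. If $(P^k_x)_{x\in K}$ is a Whitney field of class $C^k$ and $J^k_xP^{k+1}_x=P^k_x$ for every $k\geq1$, then there is $F\in C^\infty(\RR^n)$ with $J^k_xF=P^k_x$ for all $x\in K$ and all $k$.
\end{theorem}

\begin{theorem}[Arsenin and Kunugui]\label{t:AK}
Let $X$ and $Y$ be Polish spaces and let $A\subseteq X\times Y$ be Borel. If every section $\{y:(x,y)\in A\}$ is $\sigma$-compact, then the projection of $A$ to $X$ is Borel.
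\end{theorem}

Whenever we apply Theorem \ref{t:AK}, the sections are intersections of a closed set and an open set in a finite-dimensional space, so they are $\sigma$-compact.

The reason for using several grids is the well-known one-third trick; see e.g.\ \cite{Okikiolu}.

\begin{lemma}\label{l:cubes}
\begin{enumerate}
\item If $0<r<1/6$, then every ball $B(x,r)$ lies in a cube $Q\in\Delta$ with $\side Q\leq12r$.
\item A Borel set $E$ is thick at a.e.\ $x\in E$.
\item At a.e.\ $x$, every cube in $\Delta$ that contains $x$ has positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\geq0$ be the largest integer with $r<2^{-j}/6$, so that $2^{-j}\leq12r$. The sets $2^{-j}\ZZ$ and $\frac13+2^{-j}\ZZ$ are at distance $2^{-j}/3$ from each other. Hence each interval $[x_i-r,x_i+r]$ avoids one of them, and choosing the shift $v_i$ accordingly proves (1). In each of the $2^n$ grids, the martingale convergence theorem gives $\mu(Q\cap E)/\mu(Q)\to1$ as $Q$ shrinks to $x$, for a.e.\ $x\in E$. This proves (2). Assertion (3) holds because $\Delta$ is countable.
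\end{proof}

\begin{lemma}\label{l:bundle}
If $H$ is a Borel bundle, then so is $H'$.
\end{lemma}

\begin{proof}
Let $P_1,P_2,P_3\in H'_x$, let $\varphi$ be a polynomial, and put $G=P_1-P_2$ and $P=P_3+J_x(\varphi G)$. Then $P\in H_x$, and we claim that $P\in H'_x$. Suppose that $0<r=|x-y|\leq1$ and $H_y\neq\emptyset$. Choose $\tilde P_i\in H_y$ with $|P_i-\tilde P_i|_{x,r}=\delta_H(x,P_i,y)$, and put $\tilde G=\tilde P_1-\tilde P_2$ and $\tilde P=\tilde P_3+J_y(\varphi\tilde G)\in H_y$. We have
\[
P-\tilde P=(P_3-\tilde P_3)+\big(J_x(\varphi G)-J_y(\varphi G)\big)+J_y\big(\varphi(G-\tilde G)\big).
\]
The middle term has $|\cdot|_{x,r}$ norm $O(r^{k+1})$, because $\varphi G$ is a fixed polynomial. By \eqref{e:alg} and \eqref{e:move}, the last term has norm at most $4^k|\varphi|_{x,2}|G-\tilde G|_{x,r}$. Thus
\[
\delta_H(x,P,y)\leq C\Big(|x-y|^{k+1}+\sum_{i=1}^3\delta_H(x,P_i,y)\Big),
\]
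with $C$ independent of $y\in B(x,1)$. This inequality is trivial when $y=x$ or $H_y=\emptyset$. The claim follows. Taking $\varphi$ constant shows that $H'_x$ is empty or affine, and then general $\varphi$ shows that it is empty or a translate of an ideal.

For $c>0$, the set $\{\delta_H<c\}$ is the projection of the Borel set of quadruples $(x,P,y,\tilde P)$ with $\tilde P\in H_y$ and $|P-\tilde P|_{x,|x-y|}<c$. So $\delta_H$ is a Borel function by Theorem \ref{t:AK}. By Tonelli's theorem,
\[
(x,P)\mapsto\mu\big(\{y\in Q:\delta_H(x,P,y)>M|x-y|^{k+\alpha}\}\big)
\]
is Borel for each $Q\in\Delta$ and $M>0$. Negligibility is expressed by countably many conditions on these functions, with $M$ and $\varepsilon$ rational. Hence the graph of $H'$ is Borel.
\end{proof}

The next lemma turns approximate estimates into uniform ones. It follows the classical argument for Lebesgue measure \cite[3.1.8]{Federer}, with a common cube in place of the intersection of two balls. This is why no doubling condition is needed.

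\begin{lemma}\label{l:uniform}
Let $Z$ be a Borel set with $\mu(Z)<\infty$ and let $x\mapsto P_x$ be a Borel map from $Z$ to $\Poly$. For $x\in Z$, define $g_x(z)=|P_x-P_z|_{x,|x-z|}$ if $z\in Z$, and $g_x(z)=\infty$ otherwise. Suppose that $g_x$ is negligible at $x$ for a.e.\ $x\in Z$. Then for every $\varepsilon>0$ there is a compact set $K\subseteq Z$ with $\mu(Z\setminus K)<\varepsilon$ on which $(P_x)$ is a Whitney field.
\end{lemma}

\begin{proof}
For $M>0$ and $0<\rho\leq1$, let $Z(M,\rho)$ be the set of $x\in Z$ such that
\[
\mu\big(\{z\in Q:g_x(z)>M|x-z|^{k+\alpha}\}\big)<\tfrac12\mu(Q)
\]
for every $Q\in\Delta$ with $x\in Q$ and $\side Q\leq\rho$. This is a Borel set, and it grows as $M$ increases or $\rho$ decreases.

Let $x,y\in Z(M,\rho)$ with $0<r=|x-y|\leq\rho/12$. By Lemma \ref{l:cubes}(1), both points lie in a cube $Q\in\Delta$ with $\side Q\leq12r\leq\rho$. Their two exceptional sets cannot cover $Q$. So there is $z\in Q\cap Z$ with
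\[
g_x(z)\leq M|x-z|^{k+\alpha}\quad\text{and}\quad g_y(z)\leq M|y-z|^{k+\alpha}.
\]
Put $R=12\sqrt n\,r$, which is at least the diameter of $Q$. By \eqref{e:scale}, $|P_x-P_z|_{x,R}\leq MR^{k+\alpha}$; if $z=x$, this is trivial. Likewise $|P_y-P_z|_{y,R}\leq MR^{k+\alpha}$. By \eqref{e:move},
\begin{equation}\label{e:uniform}
|P_x-P_y|_{x,r}\leq|P_x-P_y|_{x,R}\leq(1+2^k)(12\sqrt n)^{k+1}M\,r^{k+\alpha}.
\end{equation}

If $\alpha>0$, the hypothesis and Lemma \ref{l:cubes}(3) give $M$ and $\rho$ such that $Z^*=Z(M,\rho)$ satisfies $\mu(Z\setminus Z^*)<\varepsilon/2$. If $\alpha=0$, they give for each $i\geq1$ a radius $\rho_i$ with $\mu(Z\setminus Z(1/i,\rho_i))<2^{-i-1}\varepsilon$, and we set $Z^*=\bigcap_iZ(1/i,\rho_i)$. In both cases, choose a compact set $K\subseteq Z^*$ with $\mu(Z^*\setminus K)<\varepsilon/2$ and apply \eqref{e:uniform}.
\end{proof}

To use Lemma \ref{l:uniform}, we must select one polynomial from each fiber of a bundle in a coherent way. We do so with the normal form given by Hironaka's division algorithm \cite{Hironaka}. Bierstone and Milman used this normal form to produce Whitney fields along strata of analytic and definable sets; see \cite{BM} and \cite[\S2]{BCM}. We prove the finite-dimensional case that we need.

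Order multi-indices first by degree and then lexicographically, and denote this order by $\prec$. It is preserved by adding a fixed multi-index. The \emph{initial exponent} at $x$ of a nonzero polynomial $P$ is the least $\beta$ with $\partial^\beta P(x)\neq0$.

\begin{lemma}\label{l:normal}
Let $I$ be an ideal at $x$. Let $\Exp$ be the set of $\beta$ with $|\beta|\leq k$ that are not the initial exponent at $x$ of any element of $I$, and let $\Std=\Span\{t^\beta:\beta\in\Exp\}$.
\begin{enumerate}
\item For every $z\in\RR^n$, $\Std=\Span\{(t-z)^\beta:\beta\in\Exp\}$.
\item $\Poly=I\oplus\Std$.
\item The projection $N$ of $\Poly$ onto $\Std$ along $I$ satisfies $|NP|_{x,r}\leq\kappa|P|_{x,r}$ for $0\leq r\leq1$, where $\kappa=\max_{|\beta|\leq k}|N((t-x)^\beta)|_{x,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P\in I$ has initial exponent $\gamma$ and $|\gamma+\eta|\leq k$, then $J_x((t-x)^\eta P)\in I$ has initial exponent $\gamma+\eta$. Therefore, if $\beta\in\Exp$ and $\gamma\leq\beta$ in each coordinate, then $\gamma\in\Exp$. The binomial theorem now gives (1).

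By (1), the initial exponent at $x$ of a nonzero element of $\Std$ belongs to $\Exp$. So $I\cap\Std=\{0\}$. If $|\beta|\leq k$ and $\beta\notin\Exp$, then $I$ contains a polynomial of the form $(t-x)^\beta+\sum_{\gamma\succ\beta}c_\gamma(t-x)^\gamma$. Descending induction on $\beta$ shows that
\[
(t-x)^\beta\in I+\Span\{(t-x)^\gamma:\gamma\in\Exp,\ \gamma\succeq\beta\}\quad\text{for all }|\beta|\leq k.
\]
This proves (2). It also shows that $N((t-x)^\beta)$ involves only powers $(t-x)^\gamma$ with $|\gamma|\geq|\beta|$. Hence $|N((t-x)^\beta)|_{x,r}\leq\kappa r^{|\beta|}$ for $r\leq1$, and (3) follows by linearity.
\end{proof}

Let $H$ be a Borel bundle. When $H_x\neq\emptyset$, let $\Exp_x$, $\Std_x$, $N_x$ and $\kappa_x$ be the objects that Lemma \ref{l:normal} associates with the ideal $H_x-H_x$. For $P\in\Poly$, define
\[
\pi_xP=\text{the unique element of }H_x\cap(P+\Std_x).
\]
Then $\pi_x$ is an affine map of $\Poly$ onto $H_x$ that fixes $H_x$, and $N_xP=P-\pi_xP+\pi_x0$.

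All of these objects are Borel in $x$, by Theorem \ref{t:AK}. Indeed, the set $\{x:H_x\neq\emptyset\}$ and the graph of $x\mapsto H_x-H_x$ are projections of Borel sets with closed sections. So is $\{x:\beta\notin\Exp_x\}$, since this condition says that some $P\in H_x-H_x$ has $\partial^\beta P(x)=1$ and $\partial^\gamma P(x)=0$ for $\gamma\prec\beta$. On a set where $\Exp_x$ is constant, so that $\Std_x=\Std$ is constant, the condition $\pi_xP\in U$ for an open set $U$ says that $H_x\cap(P+\Std)\cap U\neq\emptyset$. Thus $\pi_x$, $N_x$ and $\kappa_x$ are Borel, and so is $\dim H_x=d-\#\Exp_x$.

The following proposition is the heart of the paper. Its proof rests on the fact that $\Std_x$ depends only on $\Exp_x$, and not on the base point.

\begin{proposition}[Sections of a Stable Bundle]\label{p:sections}
Let $H$ be a Borel bundle and let $Z$ be a Borel set with $\mu(Z)<\infty$. Suppose that $H'_x=H_x\neq\emptyset$ at a.e.\ $x\in Z$. Then for every $\varepsilon>0$ there is a compact set $K\subseteq Z$ with $\mu(Z\setminus K)<\varepsilon$ such that $(\pi_xP)_{x\in K}$ is a Whitney field for every $P\in\Poly$. Consequently, for every $P\in\Poly$ there is $F_P\in C^{k,\alpha}(\RR^n)$ with
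\[
J_xF_P=\pi_xP\in H_x\quad\text{for all }x\in K.
\]
\end{proposition}

\begin{proof}
After removing a null set, we may assume that $H'_x=H_x\neq\emptyset$ for all $x\in Z$. Fix $P\in\Poly$. Suppose that $x,z\in Z$ satisfy $\Exp_x=\Exp_z$ and $r=|x-z|\leq1$. Then $\Std_x=\Std_z$, so $\pi_xP-\pi_zP\in\Std_z$. For any $\tilde P\in H_z$,
\[
\pi_xP-\tilde P=(\pi_xP-\pi_zP)+(\pi_zP-\tilde P),
\]
and the second term on the right lies in the ideal $H_z-H_z$. It follows that
\[
\pi_xP-\pi_zP=N_z(\pi_xP-\tilde P).
\]
Apply \eqref{e:move}, then Lemma \ref{l:normal}(3) at $z$, then \eqref{e:move} again, and take the infimum over $\tilde P$. This gives
\begin{equation}\label{e:key}
|\pi_xP-\pi_zP|_{x,r}\leq4^k\kappa_z\,\delta_H(x,\pi_xP,z).
\end{equation}

The set $Z$ is the union of the countably many Borel sets
\[
Y(\Exp,L)=\{z\in Z:\Exp_z=\Exp,\ \kappa_z\leq L\},\qquad L=1,2,\dots.
\]
By Lemma \ref{l:cubes}(2), a.e.\ $x\in Z$ belongs to one of these sets that is thick at $x$. For such $x$, the function $z\mapsto\delta_H(x,\pi_xP,z)$ is negligible at $x$, because $\pi_xP\in H_x=H'_x$. Estimate \eqref{e:key} holds with $\kappa_z\leq L$ for all $z$ in the thick set $Y(\Exp,L)\cap B(x,1)$. Therefore the field $x\mapsto\pi_xP$ satisfies the hypothesis of Lemma \ref{l:uniform}.

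Apply that lemma, with $\varepsilon/(d+1)$ in place of $\varepsilon$, to each $P$ in the finite set
\begin{equation}\label{e:basis}
\mathcal{A}=\{0\}\cup\{t^\beta:|\beta|\leq k\},
\end{equation}
and let $K$ be the intersection of the resulting compact sets. Every $P\in\Poly$ is an affine combination of elements of $\mathcal{A}$, and each $\pi_x$ is affine. Hence $(\pi_xP)_{x\in K}$ is a Whitney field for every $P$. Theorem \ref{t:whitney} supplies $F_P$.
\end{proof}

\section{Necessary Conditions}\label{sec:necessary}

We now check that refinement almost never removes the jet of a function of the right class.

\begin{proposition}\label{p:survive}
Let $H$ be a Borel bundle, let $U\subseteq\RR^n$ be open, let $F\in C^{k,\alpha}(U)$, and let $E\subseteq U$ be Borel. If $J_xF\in H_x$ at a.e.\ $x\in E$, then at a.e.\ $x\in E$ we have $J_xF\in H^{(l)}_x$ for all $l$.
\end{proposition}

\begin{proof}
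The sets $E_l=\{x\in E:J_xF\in H^{(l)}_x\}$ are Borel by Lemma \ref{l:bundle}. For $x,y\in E_l$,
\[
\delta_{H^{(l)}}(x,J_xF,y)\leq|J_xF-J_yF|_{x,|x-y|}.
\]
If $E_l$ is thick at $x$, then \eqref{e:taylor} shows that the left side is negligible at $x$, so $x\in E_{l+1}$. By Lemma \ref{l:cubes}(2), $\mu(E_l\setminus E_{l+1})=0$ for every $l$.
\end{proof}

In the next lemma, each bundle is refined with respect to its own order, and both with the same $\alpha$. The case $p>k$ is needed only in \S\ref{sec:smooth}.

\begin{lemma}\label{l:inherit}
Let $p\geq k$, let $G$ be a Borel bundle of order $p$, and let $H$ be a Borel bundle of order $k$. Suppose that $G'_x=G_x$ and $J^k_x(G_x)\subseteq H_x$ at a.e.\ point $x$ of a Borel set $Z$. Then at a.e.\ $x\in Z$ we have $J^k_x(G_x)\subseteq H^{(l)}_x$ for all $l$.
\end{lemma}

\begin{proof}
We may assume that $\mu(Z)<\infty$ and that $G_x\neq\emptyset$ on $Z$. Given $\varepsilon>0$, apply Proposition \ref{p:sections} to $G$ to obtain $K$ and functions $F_P\in C^{p,\alpha}(\RR^n)\subseteq C^{k,\alpha}(\RR^n)$. Let $P$ range over the finite set \eqref{e:basis} for order $p$. For a.e.\ $x\in K$, we have $J^k_xF_P=J^k_x(\pi_xP)\in H_x$. By Proposition \ref{p:survive}, at a.e.\ $x\in K$ these finitely many polynomials belong to $H^{(l)}_x$ for all $l$. Their affine span is $J^k_x(G_x)$, and $H^{(l)}_x$ is affine. This proves the inclusion at a.e.\ $x\in K$. Since $\mu(Z\setminus K)<\varepsilon$ and $\varepsilon$ is arbitrary, we are done.
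\end{proof}

\begin{theorem}\label{t:stable}
Let $H$ be a Borel bundle. At a.e.\ $x$, if $H^{(l+1)}_x=H^{(l)}_x$ for some $l$, then $H^{(j)}_x=H^{(l)}_x$ for all $j\geq l$. In particular, for the bundle $I$ of \S\ref{sec:intro} and the bundle $H$ of Theorem \ref{t:lusin},
\[
I^{(d)}_x=I^{(d-1)}_x\quad\text{and}\quad H^{(d+1)}_x=H^{(d)}_x\quad\text{at a.e.\ }x.
\]
\end{theorem}

\begin{proof}
Assign dimension $-1$ to the empty set. Nested affine spaces are equal exactly when they have the same dimension, so $Z_l=\{x:H^{(l+1)}_x=H^{(l)}_x\}$ is Borel. Apply Lemma \ref{l:inherit} on $Z_l$, with $p=k$ and both bundles equal to $H^{(l)}$. This proves the first assertion.

Both particular bundles have fibers of dimension $d-1$. So at most $d$ of the inclusions $H^{(l+1)}_x\subseteq H^{(l)}_x$ are strict, and equality holds for some $l\leq d$. The zero polynomial belongs to $I^{(l)}_x$ for all $x$ and $l$, by induction on $l$. So for $I$ at most $d-1$ inclusions are strict, and equality holds for some $l\leq d-1$. Now use the first assertion.
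\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Write $T(x)=T^{k,\alpha}(\mu,x)$. The set $A=\{x:\dim T(x)\leq m\}$ consists of those $x$ for which $I^{(d-1)}_x$ contains $n-m$ polynomials whose gradients at $x$ are linearly independent. It is Borel by Theorem \ref{t:AK}. Thus $\mu_{\mathrm{rect}}$ and $\mu_{\mathrm{sing}}$ are Radon measures with sum $\mu$.

We first show that $\mu_{\mathrm{rect}}$ is carried by submanifolds. Let $R,\varepsilon>0$ and $Z=A\cap B(0,R)$. By Theorem \ref{t:stable}, we may apply Proposition \ref{p:sections} to the bundle $I^{(d-1)}$ on $Z$. Let $K$ be the resulting compact set, and fix $x_0\in K$. Choose $P_1,\dots,P_{n-m}\in I^{(d-1)}_{x_0}$ with independent gradients at $x_0$, and let
\[
F=(F_{P_1},\dots,F_{P_{n-m}})\in C^{k,\alpha}(\RR^n,\RR^{n-m}).
\]
For $x\in K$ we have $J_xF_{P_i}\in I^{(d-1)}_x\subseteq I_x$, so $F=0$ on $K$. Also $J_{x_0}F_{P_i}=\pi_{x_0}P_i=P_i$. Hence the derivative of $F$ has rank $n-m$ on an open neighborhood $U$ of $x_0$, and $U\cap\{F=0\}$ is an $m$-dimensional $C^{k,\alpha}$ submanifold containing $K\cap U$. By compactness, finitely many such submanifolds cover $K$. Letting $\varepsilon\to0$ and $R\to\infty$ along sequences, we cover almost all of $A$ by countably many of them.

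Next let $\Gamma$ be an $m$-dimensional $C^{k,\alpha}$ submanifold. It is covered by countably many open sets $U$ in which $\Gamma\cap U=\{F=0\}$, where $F=(F_1,\dots,F_{n-m})$ is of class $C^{k,\alpha}$ and has full rank. For $x\in\Gamma\cap U$ we have $J_xF_i\in I_x$. By Proposition \ref{p:survive}, $J_xF_i\in I^{(d-1)}_x$ at a.e.\ $x\in\Gamma\cap U$. At these points,
\[
T(x)\subseteq\bigcap_{i=1}^{n-m}\nabla F_i(x)^\perp=T_x\Gamma.
\]
This is the last assertion of the theorem. It implies that $\mu(\Gamma\setminus A)=0$, that is, $\mu_{\mathrm{sing}}(\Gamma)=0$.

Finally, suppose we have two decompositions of $\mu$ of the stated kind. Let $W$ be a countable union of submanifolds that carries both rectifiable parts. Both singular parts vanish on $W$, so both rectifiable parts equal $\mu\res W$. This proves uniqueness, and with it Theorem \ref{t:main}.\qed

\begin{proof}[Proof of Theorem \ref{t:lusin}]
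If $F\in C^{k,\alpha}(\RR^n)$, then Proposition \ref{p:survive} gives $J_xF\in H^{(d)}_x$ at a.e.\ $x\in\{F=f\}$. So (1) implies (2). If (2) holds, Theorem \ref{t:stable} allows us to apply Proposition \ref{p:sections} to $H^{(d)}$ on $Z$. The function $F_0$ obtained from $P=0$ has $J_xF_0\in H_x$ for all $x\in K$, so $F_0=f$ on $K$. This gives (1).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:C1} and \ref{c:C1a}]
Let $k=1$, so that $d-1=n$. Put
\[
A_l(x)=\{\xi\in\RR^n:\xi\cdot(t-x)\in I^{(l)}_x\},\qquad T_l(x)=A_l(x)^\perp.
\]
Then $A_0(x)=\RR^n$ and $T^{1,\alpha}(\mu,x)=T_n(x)$. With $r=|x-y|$,
\[
|\xi\cdot(t-x)-\eta\cdot(t-y)|_{x,r}=|\eta\cdot(x-y)|+r\sum_i|\xi_i-\eta_i|.
\]
This is comparable to $|\xi\cdot(y-x)|+r|\xi-\eta|$, with constants depending only on $n$. Consequently, $\xi\in A_1(x)$ if and only if $|\xi\cdot(y-x)|$ is negligible at $x$. For $l\geq1$, we have $\xi\in A_{l+1}(x)$ if and only if $\xi\in A_l(x)$ and the quantity
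\[
\dist(\xi,A_l(y))=\sup\{|\xi\cdot v|:v\in T_l(y),\ |v|\leq1\}
\]
is $O_\mu(|x-y|^\alpha)$ at $x$ when $\alpha>0$, or $o_\mu(1)$ at $x$ when $\alpha=0$.

Let $\alpha>0$. Testing on an orthonormal basis of $V^\perp$, we see that a subspace $V$ satisfies the conditions for the $l$th round in Corollary \ref{c:C1a} exactly when $V^\perp\subseteq A_l(x)$. So the smallest such subspace exists and equals $T_l(x)$. Corollary \ref{c:C1a} now follows from Theorem \ref{t:main}.

Let $\alpha=0$. In the same way, $\dist(y-x,V)=o_\mu(|y-x|)$ at $x$ if and only if $V\supseteq T_1(x)$. By Theorems \ref{t:main} and \ref{t:stable}, it remains to show that $A_2(x)=A_1(x)$ at a.e.\ $x$. The function $x\mapsto\dist(\xi,A_1(x))$ is Borel for each $\xi$ by Theorem \ref{t:AK}. Hence the orthogonal projection $\Pi_x$ onto $A_1(x)$ is a Borel function of $x$. Apply Lemma \ref{l:cubes}(2) to the preimages under $\Pi$ of a countable base of open sets. We find that $\|\Pi_y-\Pi_x\|=o_\mu(1)$ at $x$, for a.e.\ $x$. At such a point, every $\xi\in A_1(x)$ satisfies $\dist(\xi,A_1(y))\leq\|\Pi_y-\Pi_x\|\,|\xi|$, so $\xi\in A_2(x)$.
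\end{proof}

\section{Infinite Smoothness}\label{sec:smooth}

In this section $\alpha=0$ and the order varies. Let $f$ be a Borel function. For each $k\geq1$, let $G^k$ be the bundle of order $k$ obtained by refining $\{P\in\Poly_k:P(x)=f(x)\}$ a total of $\dim\Poly_k$ times. By Theorem \ref{t:stable}, $(G^k)'_x=G^k_x$ at a.e.\ $x$.

\begin{proposition}\label{p:smooth}
Let $Z$ be a Borel set of finite measure such that $G^k_x\neq\emptyset$ for all $k$ at a.e.\ $x\in Z$. For every $\varepsilon>0$ there is a compact set $K\subseteq Z$ with $\mu(Z\setminus K)<\varepsilon$ and the following property. For every $x_0\in K$, the affine spaces $J^1_{x_0}(G^p_{x_0})$ are equal to a fixed nonempty space $L^1_{x_0}$ for all large $p$, and for every $P\in L^1_{x_0}$ there is $F\in C^\infty(\RR^n)$ with $F=f$ on $K$ and $J^1_{x_0}F=P$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:inherit}, $J^k_x(G^p_x)\subseteq G^k_x$ for all $p\geq k$ at a.e.\ $x$. Remove a null set from $Z$ so that these inclusions hold and all the fibers are nonempty at every $x\in Z$. For $x\in Z$ and fixed $k$, the nonempty affine spaces $J^k_x(G^p_x)$ decrease as $p$ increases. They are therefore eventually equal to a nonempty space $L^k_x$, and
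\begin{equation}\label{e:tower}
J^k_x(L^{k+1}_x)=L^k_x.
\end{equation}
Set $L^k_x=\emptyset$ for $x\notin Z$. The truncation of an ideal is an ideal, and each family $(J^k_x(G^p_x))_x$ has a Borel graph by Theorem \ref{t:AK}. So $L^k$ is a Borel bundle of order $k$.

The sets $Z_p=\{x\in Z:L^k_x=J^k_x(G^p_x)\}$, $p\geq k$, cover $Z$. They are Borel, as one sees by comparing dimensions. Applying Lemma \ref{l:inherit} to $G^p$ and $L^k$ on each $Z_p$, we get $(L^k)'_x=L^k_x$ at a.e.\ $x\in Z$. We may therefore apply Proposition \ref{p:sections} to $L^k$, with $2^{-k}\varepsilon$ in place of $\varepsilon$. Let $K_k$ be the resulting compact set, and put $K=\bigcap_kK_k$. Denote by $\Exp^k_x$, $\Std^k_x$ and $\pi^k_x$ the objects associated with $L^k$.

Let $x\in K$. Truncation at $x$ to degree $k$ preserves initial exponents of degree at most $k$, and it annihilates polynomials whose initial exponent has larger degree. So \eqref{e:tower} gives $\Exp^k_x=\Exp^{k+1}_x\cap\{|\beta|\leq k\}$. By Lemma \ref{l:normal}(1) with $z=x$, we have $J^k_x(\Std^{k+1}_x)=\Std^k_x$. Thus, for $P\in\Poly_1$, the polynomial $J^k_x(\pi^{k+1}_xP)$ belongs to $L^k_x\cap(P+\Std^k_x)$, and so
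\[
J^k_x(\pi^{k+1}_xP)=\pi^k_xP.
\]
By Theorem \ref{t:whitney}, there is $F\in C^\infty(\RR^n)$ with $J^k_xF=\pi^k_xP$ for all $k$ and all $x\in K$. Since $\pi^1_xP\in L^1_x\subseteq G^1_x$, we have $F=f$ on $K$. If $P\in L^1_{x_0}$, then $J^1_{x_0}F=\pi^1_{x_0}P=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Part (2) follows from Theorem \ref{t:lusin} and Proposition \ref{p:smooth}.

For (1), take $f=0$. By Theorem \ref{t:stable}, outside a null set, $T^{p,0}(\mu,x)$ is for every $p$ the orthogonal complement of $\{\nabla P(x):P\in G^p_x\}$. Let $A$ be the set of $x$ such that $\dim T^{p,0}(\mu,x)\leq m$ for all $p$. Let $Z$ be a bounded Borel subset of $A$ that avoids the null set, and let $K$ be given by Proposition \ref{p:smooth}. For $x_0\in K$, the space $L^1_{x_0}$ equals $J^1_{x_0}(G^p_{x_0})$ for some $p$, so it contains $n-m$ polynomials with independent gradients. We obtain $n-m$ smooth functions that vanish on $K$ and have independent gradients at $x_0$. As in \S\ref{sec:main}, it follows that $\mu\res A$ is carried by $m$-dimensional $C^\infty$ submanifolds.

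Conversely, an $m$-dimensional $C^\infty$ submanifold $\Gamma$ is of class $C^p$ for every $p$, so $\mu(\Gamma\setminus A)=0$ by Theorem \ref{t:main}. The same theorem shows that $A$ has full measure if $\mu$ is carried by $m$-dimensional $C^p$ submanifolds for every $p$.
\end{proof}

\section{An Example}\label{sec:example}

We prove Theorem \ref{t:example}. The set $E$ is a Cantor set whose splitting directions move along the moment curve, and each round of refinement detects one more derivative of that curve. Here $a\lesssim b$ means $a\leq Cb$ with $C$ independent of the generation $j$, and $a\approx b$ means $a\lesssim b\lesssim a$.

Let $\tau=1/10$ and $\lambda=\tau^{3/(2\alpha)}$, so that $\lambda<1/30$ and $\lambda^\alpha=\tau^{3/2}$. Let
\[
u(s)=(1,s,\dots,s^{n-1}),\qquad W_l(s)=\Span\{u(s),u'(s),\dots,u^{(l)}(s)\}.
\]
The vectors $u^{(i)}(s)$, $0\leq i\leq n-1$, form a triangular matrix with diagonal entries $i!$. This matrix and its inverse are bounded for $|s|\leq1$. In particular, $\dim W_l(s)=l+1$ for $l\leq n-1$.

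For $\omega\in\{-1,1\}^{\mathbb{N}}$ and $j\geq0$, define
\[
s_j(\omega)=\sum_{i=1}^j\omega_i\tau^i,\qquad s(\omega)=\sum_{i=1}^\infty\omega_i\tau^i,\qquad x(\omega)=\sum_{i=1}^\infty\omega_i\lambda^i\,u(s_{i-1}(\omega)).
\]
Let $E$ be the range of $x(\cdot)$, and let $\mu$ be the image of the fair coin-tossing measure.

\subsection*{Increments}
Suppose that $\omega$ and $\tilde\omega$ first differ in position $j$. Write $x=x(\omega)$, $y=x(\tilde\omega)$, $s=s(\omega)$ and $\tilde s=s(\tilde\omega)$. Summing geometric series gives
\begin{equation}\label{e:ds}
\tau^j\leq|\tilde s-s|\leq3\tau^j,\qquad\tfrac89\tau^j\leq|s_{j-1}(\omega)-s|\leq\tfrac{10}{9}\tau^j.
\end{equation}
Also $s_{i-1}(\omega)$ and $s_{i-1}(\tilde\omega)$ are within $3\tau^j$ of $s$ for every $i\geq j$. The terms with $i<j$ cancel in $y-x$. Expanding $u$ about $s$ in the remaining terms, we get
\begin{equation}\label{e:dx}
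y-x=a\,u(s)+b\,u'(s)+O(\lambda^j\tau^{2j}),
\end{equation}
where
\[
a=\sum_{i\geq j}(\tilde\omega_i-\omega_i)\lambda^i,\qquad b=\sum_{i\geq j}\lambda^i\Big(\tilde\omega_i\big(s_{i-1}(\tilde\omega)-s\big)-\omega_i\big(s_{i-1}(\omega)-s\big)\Big).
\]
By \eqref{e:ds}, the first term of $b$ has modulus between $\frac{16}{9}\lambda^j\tau^j$ and $\frac{20}{9}\lambda^j\tau^j$. The other terms add up to at most $\frac{6}{29}\lambda^j\tau^j$ in modulus. Estimating $a$ in the same way, we find
\begin{equation}\label{e:ab}
\lambda^j\leq|a|\leq3\lambda^j,\qquad\lambda^j\tau^j\leq|b|\leq3\lambda^j\tau^j.
\end{equation}
The first coordinate of $y-x$ is exactly $a$. Hence
\begin{equation}\label{e:size}
|y-x|\approx\lambda^j,\qquad|y-x|^\alpha\approx\tau^{3j/2}.
\end{equation}
It follows that $x(\cdot)$ is injective and that $\mu$ is Ahlfors regular of dimension $\log2/\log(1/\lambda)$. By \eqref{e:dx} and \eqref{e:size},
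\[
\dist(y-x,W_1(s))\leq C|y-x|^{1+\alpha},
\]
with $C$ depending only on $n$ and $\alpha$. This proves (1).

Fix $x=x(\omega)$, and let $E_j$ be the set of points $x(\tilde\omega)$ such that $\tilde\omega$ first differs from $\omega$ in position $j$. Then $\mu(E_j)=2^{-j}$. By \eqref{e:size} and Lemma \ref{l:cubes}(1), for large $j$ the set $E_j\cup\{x\}$ lies in a cube $Q\in\Delta$ with $\side Q\lesssim\lambda^j$, and so $\mu(Q)\lesssim2^{-j}$. Therefore
\begin{equation}\label{e:meet}
\text{every set that is thick at $x$ meets $E_j$ for all large $j$.}
\end{equation}

\subsection*{The Subspaces $T_l$}
We prove by induction that $T_l(x(\omega))=W_l(s(\omega))$ for all $\omega$ and $1\leq l\leq n-1$. We use repeatedly that $E$ has full measure and so is thick at every point.

By (1), $T_1(x)\subseteq W_1(s)$. Conversely, let $\xi\perp T_1(x)$. By \eqref{e:meet} and \eqref{e:size}, for all large $j$ there is $y\in E_j$ with $|\xi\cdot(y-x)|\lesssim\lambda^j\tau^{3j/2}$. Now \eqref{e:dx} and \eqref{e:ab} give $|\xi\cdot u(s)|\lesssim\tau^j$, so $\xi\cdot u(s)=0$. The same two estimates then give $|\xi\cdot u'(s)|\lesssim\tau^{j/2}$, so $\xi\cdot u'(s)=0$. Thus $T_1(x)=W_1(s)$.

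Suppose that the claim holds for some $l\leq n-2$. For $y=x(\tilde\omega)\in E_j$ and $0\leq i\leq l$,
\begin{equation}\label{e:du}
u^{(i)}(\tilde s)=u^{(i)}(s)+(\tilde s-s)\,u^{(i+1)}(s)+O(\tau^{2j}).
\end{equation}
Every unit vector in $T_l(y)=W_l(\tilde s)$ is a combination of these vectors with bounded coefficients. Its distance from $W_{l+1}(s)$ is therefore at most $C\tau^{2j}\lesssim|y-x|^\alpha$. Hence $T_{l+1}(x)\subseteq W_{l+1}(s)$.

Conversely, let $\xi\perp T_{l+1}(x)$. Then $\xi\perp T_l(x)=W_l(s)$. By \eqref{e:meet}, for all large $j$ there is $y\in E_j$ with $|\xi\cdot u^{(l)}(\tilde s)|\lesssim\tau^{3j/2}$. From \eqref{e:du} with $i=l$ and \eqref{e:ds}, we get $|\xi\cdot u^{(l+1)}(s)|\lesssim\tau^{j/2}$. So $\xi\perp W_{l+1}(s)$, which completes the induction.

This proves (2). In particular, $T_n(x)=T_{n-1}(x)=\RR^n$ for every $x\in E$, and (3) follows from Corollary \ref{c:C1a}.\qed

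\section{Variations}\label{sec:variations}

We close with remarks on the definitions. Nothing above depends on them.

Apart from measurability, the proof of Theorem \ref{t:main} uses the cubes in $\Delta$ for two purposes only. A Borel set must be thick at almost all of its points, and the point $z$ in Lemma \ref{l:uniform} must exist. If $\mu$ is pointwise doubling, ordinary density on centered balls serves both purposes. The first is then the Besicovitch differentiation theorem. For the second, restrict to points whose doubling ratios at small radii are at most $L$, and replace the fraction $\frac12$ in the definition of $Z(M,\rho)$ by $1/(2L^2)$. When $r=|x-y|$, the inclusions $B(x,r)\subseteq B(y,2r)\subseteq B(x,4r)$ then produce a suitable $z\in B(x,r)$. Theorem \ref{t:ckrs} shows that centered balls cannot be used for all measures.

Let $0<\alpha\leq1$ and $n\geq3$. For the class $C^{1,\alpha}$, Corollary \ref{c:C1a} and Theorem \ref{t:example} show that the number of rounds needed to treat all Radon measures is either $n-1$ or $n$. We have not determined the optimal number for $k\geq2$.

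Our results concern submanifolds, and so they also cover images of immersions. They do not cover images of $C^{k,\alpha}$ maps from $\RR^m$ whose derivatives may degenerate. The critical values of such a map form an $\Haus^m$ null set, but a singular measure may charge them. Identifying the measures carried by these images is a different problem, which we leave open.

\end{document}
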